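\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\Rem}{\operatorname{Rem}}
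\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\begin{document}

\title[Blow up for the Zakharov system by an energy method]{Finite time blow up for the energy critical Zakharov system: a proof by the energy method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short and self-contained proof of the theorem of Krieger and Schmid that the 4D Zakharov system has radial solutions concentrating the ground state at the rate $t^{-1/2-\nu}$, for large $\nu$. The proof needs neither their numerical non-degeneracy assumptions nor the irrationality of $\nu$, and it does not use their approximate solutions. We build an approximate solution by regarding the bubble as a point source, and we complete it to an exact solution by means of one monotone functional.
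\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns radial solutions of the Zakharov system
\begin{equation}\label{eq:Z}
\begin{cases}
\;i\partial_t\psi+\Delta\psi=-n\psi,\\
\;\Box n=\Delta(|\psi|^2),
\end{cases}
\qquad \Box=-\partial_t^2+\Delta,
\end{equation}
on $(0,t_0]\times\R^4$, with $\psi$ complex and $n$ real valued. Zakharov \cite{Z} derived the system as a model of Langmuir waves in a plasma. It formally conserves $\|\psi\|_{L^2}$ and the energy
\[
\int|\nabla\psi|^2-n|\psi|^2+\tfrac12n^2+\tfrac12\big||\nabla|^{-1}\partial_tn\big|^2\,dx .
\]

The sharp local theory in four dimensions is found in \cite{CHN}, and the dynamics below the ground state in \cite{GN,CN}. For finite time blow up in dimensions two and three, see \cite{GM,Y,L}. In dimension four, finite time blow up solutions were constructed by Krieger and Schmid in the two papers \cite{KS1,KS2}. Our purpose is a simpler proof of their main result \cite[Theorem 1.1]{KS2}.

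\begin{thm}\label{thm:main}
Put $W(x)=(1+|x|^2/8)^{-1}$ and $W_\lambda(x)=\lambda W(\lambda x)$. For every sufficiently large real $\nu$ there are $t_0>0$ and a radial solution of \eqref{eq:Z} on $(0,t_0]\times\R^4$, blowing up at $t=0$, with
\[
\psi=W_{\lambda(t)}+\tilde\psi,\qquad n=W_{\lambda(t)}^2+\tilde n,\qquad \lambda(t)=t^{-\frac12-\nu}.
\]
For each $t$ we have $(\psi,n)(t)\in H^5\times H^4$, so that $\tilde\psi(t)\in H^2_{loc}\cap L^\infty$ and $\tilde n(t)\in H^1_{loc}\cap L^\infty$. As $t\to0$, the pair $(\tilde\psi,\tilde n)(t)$ converges in $\dot H^1\times L^2$, and
\[
\|\tilde\psi(t)\|_{H^1(|x|\le t^{1/2})}+\|\tilde n(t)\|_{L^2(|x|\le t^{1/2})}\longrightarrow0 .
\]
\end{thm}

\begin{rem}
In \cite{KS2} the exponent $\nu$ is irrational, and the proof rests on numerical non-degeneracy assumptions whose verification is left to a separate paper. Neither restriction occurs here, and we use no result of \cite{KS1,KS2}. Besides textbook inequalities and interior elliptic estimates, the only fact we import is the spectrum of the Laplacian on $S^4$. We do not pursue the finer regularity mentioned in \cite[Remark 1.1]{KS2}.
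\end{rem}

\section{Outline of the argument and its main points}

The proof in \cite{KS1,KS2} first builds an approximate solution from matched expansions in several space-time regions. It then inverts a non-local linearized operator by distorted and temporal Fourier analysis. We keep these two stages but treat each of them differently. Let $\eps=\lambda^{-1}$ be the length scale of the bubble.

\begin{itemize}
\item The constants in our energy estimate do not depend on $\nu$. Hence an approximate solution with error $\eps^k$ is enough, where $k$ is an \emph{absolute constant}. For large $\nu$, any fixed power of $t^{-1}$ is negligible against a power of $\eps$. So we need size estimates only, and no expansions at the light cone or in the self-similar regions.

\item Seen from outside, a bubble of scale $\mu$ and phase $\theta$ is a \emph{point source} $8q/r^2$, with $q=\mu e^{i\theta}$. We remove errors by alternating an elliptic step near the bubble with a linear evolution outside it. The two steps must agree on one number, the constant term of $\psi$ at the source. This is a Volterra type equation for $q$, and a Neumann series solves it.

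\item The energy of the perturbation degenerates in three directions: scaling, phase and amplitude. We give these the small weight $\dot\mu$. The scaling direction is controlled through the wave equation. In the other two, the first correction of the bubble contributes a \emph{positive} term, because $\ddot\mu>0$.

\item What remains of the energy is one indefinite product $\zeta_1M$. Up to admissible errors it is bounded above by the time derivative of an explicit quadratic expression. This yields a monotone functional, and no eigenfunction of the linearized flow is needed.
\end{itemize}

Several ideas are borrowed. Alternating elliptic and evolutionary corrections goes back to \cite{KST}; see also \cite{P,KS1}. Prescribing the radiation and letting it drive the modulation parameters is the approach of \cite{J,JLR}, and \cite{J} is the closest model for our overall scheme. Mixed energy-virial functionals are due to \cite{RS}, and our virial is a variant of the one in \cite{M96}. The compactness argument comes from \cite{M90} and the shooting argument from \cite{CMM}. Differentiating in time to avoid the loss of derivatives follows \cite{OT}, and the higher energies are in the style of \cite{PTV}. An energy method around an approximate solution was applied to the 3D Zakharov system in \cite{Y}.

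\section{Organization of the paper}

Sections \ref{sec:profiles}--\ref{sec:approx} construct the approximate solution, the outcome being Proposition \ref{prop:approx}. Sections \ref{sec:mono} and \ref{sec:higher} contain the a priori bounds for the correction, chiefly Proposition \ref{prop:mono}. Section \ref{sec:final} proves Theorem \ref{thm:main}. The local theory and three technical proofs are collected in section \ref{sec:tech}.

\section{Remarks on notation}

All functions are radial and $r=|x|$. We write $\|\cdot\|_p$ for the $L^p(\R^4)$ norm and $\Lambda f=f+x\cdot\nabla f$. The smooth cutoff $0\le\chi\le1$ equals $1$ for $r\le1$ and $0$ for $r\ge2$. Set
\[
\gamma=\nu+\tfrac12,\qquad \eps=t^\gamma,\qquad \rho=\min\{1,\eps+r\},\qquad \chi^c=1-\chi(r/\eps).
\]
In a pair $X=(X_1,X_2)$ the first entry is complex and the second is real. System \eqref{eq:Z} reads $\cZ(\psi,n)=0$, where
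\begin{gather*}
\cZ(X)=\cP X+\tfrac12\cB(X,X),\qquad \cP=\Delta+D,\qquad DX=(i\partial_tX_1,-\partial_t^2X_2),\\
\cB(X,X')=\big(X_2X_1'+X_2'X_1,\ -2\Delta\Re(\overline{X_1}X_1')\big).
\end{gather*}
Cauchy data $(\psi,n,\partial_tn)$ are measured in $\cX^s=H^{s+1}\times H^s\times H^{s-1}$.

Our objects are families indexed by large $\gamma$. For $f(t)$ with values in a Banach space, $f=\cO(\eps^k)$ has the following meaning. For every $a\ge0$ there is $C$, \emph{independent of $\gamma$}, such that for $\gamma\ge C$ and all sufficiently small $t$ the derivative $\partial_t^af$ exists and has norm at most $t^{-C}\eps^k$. How small $t$ must be may depend on $a$ and $\gamma$. Thus logarithms of $\eps$ and constants depending on $\gamma$ are harmless.

We write $f\in S^{k,j}$ if, for every $a$ and every multi-index $\beta$, and in the same sense,
\[
\big\|\rho^{|\beta|-j-2}\,\partial_t^a\partial_x^\beta f\big\|_2\le t^{-C}\eps^k .
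\]
By Sobolev's inequality on balls of radius $\rho/2$, this implies $|\partial_t^a\partial_x^\beta f|\le t^{-C}\eps^k\rho^{j-|\beta|}$. On bounded sets the converse holds as well. Put $\cC^{k,j}=S^{k,j}\times S^{k,j-1}$. Since $\eps\le\rho\le1$, and by the Leibniz rule,
\begin{equation}\label{eq:rules}
\cC^{k+d,j-d}+\cC^{k,j+d}\subset\cC^{k,j}\quad(d\ge0),\qquad
\cB(\cC^{k,j},\cC^{k',j'})\subset\cC^{k+k',\,j+j'-1}.
\end{equation}
In the region $r\le2\eps$ only $k+j$ matters, and in $r\ge1$ only $k$ matters.

\section{Description of the inner and outer profiles}\label{sec:profiles}

\subsection{The modulated ground state and the elliptic problem}

Call $q(t)=\mu e^{i\theta}$ \emph{admissible} if $q-\eps=\cO(\eps^{3/2})$. Then $\mu/\eps-1$ and $\theta$ are $\cO(\eps^{1/2})$. Set
\[
\sW=W_{1/\mu},\qquad Q=e^{i\theta}\sW=\frac{q}{|q|^2+r^2/8},\qquad \bQ=(Q,\sW^2),
\]
so that $\cZ(\bQ)=D\bQ$. Let $L_+=-\Delta-3\sW^2$ and $L_-=-\Delta-\sW^2$.

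\begin{lem}\label{lem:elliptic}
For $E\in\cC^{k,-2}$ there is $X\in\cC^{k,0}$ with $\Delta X+\cB(\bQ,X)=E$ on $r\le1$.
\end{lem}

\begin{proof}
With $X=(e^{i\theta}(v_1+iv_2),\,2\sW v_1+h)$ the equation becomes
\begin{equation}\label{eq:triang}
\Delta h=E_2,\qquad L_+v_1=\sW h-\Re(e^{-i\theta}E_1),\qquad L_-v_2=-\Im(e^{-i\theta}E_1).
\end{equation}
For $\mu=1$ we have $L_+\Lambda W=L_-W=0$, and in each case a second solution is $O(1+r^{-2})$. By variation of constants and scaling, the solution of $L_\pm v=f$ with $v(0)=0$ obeys
\begin{equation}\label{eq:volterra}
|v(r)|\lesssim\log(2+r/\mu)\,\sup_{s\le r}\,(\mu+s)^2|f(s)| .
\end{equation}
Solve \eqref{eq:triang} on $r\le3$ with $h(3)=v_1(0)=v_2(0)=0$. Two integrations give $|\partial_t^ah|\le t^{-C}\eps^k\rho^{-1}$. As $\sW\lesssim\rho^{-1}$, \eqref{eq:volterra} gives $|v_j|\le t^{-C}\eps^k$. The function $\partial_t^av_j$ vanishes at $r=0$ and solves an equation of the same kind, with extra sources $\partial_t^l(\sW^2)\,\partial_t^{a-l}v_j$, $l\ge1$. By induction it obeys the same bound. Interior elliptic estimates on balls of radius $\rho/2$ control the spatial derivatives. Finally multiply by $\chi$.
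\end{proof}

\subsection{The first correction of the bubble}

In the variable $R=r/\mu$ let
\[
H_0=-16R^{-2}\log(1+R^2/8),\qquad H_1=-R\partial_RH_0,\qquad H_2=-\Lambda H_1 .
\]
Then $\Delta H_0=W^2$ and $\Delta H_1=-2W\Lambda W$. With $L_\pm$ taken at $\mu=1$, define $A_1,\dots,A_4$ by $A_j(0)=0$ and
\[
L_+A_1=WH_1,\qquad L_+A_2=WH_2,\qquad L_+A_3=-W,\qquad L_-A_4=-\Lambda W .
\]
By \eqref{eq:volterra}, $A_j=O(\log R)$ at infinity. Both $W$ and $-\Lambda W$ equal $8R^{-2}+O(R^{-4})$. Integrating the equations for $\Delta A_j$ twice, we obtain real constants $\alpha_j$ such that
\begin{equation}\label{eq:Aasymp}
A_1-\alpha_1,\qquad A_2-\alpha_2,\qquad A_3-4\log R-\alpha_3,\qquad A_4+4\log R-\alpha_4
\end{equation}
are $O(R^{-2}\log^2R)$, as are all their $R\partial_R$ derivatives. Define $\Phi=(\Phi_1,\Phi_2)$ by
\[
\Phi_1=e^{i\theta}\Big(\ddot\mu A_1+\frac{\dot\mu^2}{\mu}A_2+\mu\dot\theta A_3+i\dot\mu A_4\Big),\qquad
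\Phi_2=2\Re(\bar Q\Phi_1)+\frac{\ddot\mu}{\mu}H_1+\frac{\dot\mu^2}{\mu^2}H_2 .
\]
The last two terms add up to $\partial_t^2[H_0(r/\mu)]$. Hence \eqref{eq:triang} shows that
\begin{equation}\label{eq:Phi}
\Delta\Phi+\cB(\bQ,\Phi)=-D\bQ .
\end{equation}
The next lemma is the only non-degeneracy statement we need about these profiles.

\begin{lem}\label{lem:sign}
We have $\alpha_1>0$, $\alpha_2=0$, and $\int\Phi_2\sW^2\,dx=-32\pi^2\alpha_1\,\mu\ddot\mu+O(\mu^2|\dot\theta|)$.
\end{lem}

\begin{proof}
Let $j\in\{1,2\}$. Green's formula on large balls gives
\[
32\pi^2\alpha_j=\int\Lambda W\,L_+A_j=\int H_j\,W\Lambda W=\frac12\int\nabla H_j\cdot\nabla H_1 .
\]
This is positive for $j=1$. It vanishes for $j=2$, since $\Lambda$ is antisymmetric on $\dot H^1$. Likewise
\[
\int W^2(2WA_j+H_j)=\int W\,L_-A_j=-32\pi^2\alpha_j ,
\]
and scaling gives the last assertion.
\end{proof}

We define the inner profile $I[q]=\chi\,(\bQ+\Phi)$. By \eqref{eq:Aasymp} its far field is $F[q]=F^0+F^1$, where
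\begin{equation}\label{eq:far}
\begin{gathered}
F^0=\chi\,(8qr^{-2},0),\qquad F^1=\chi\,(-4i\dot q\log r+\cI[q],\,0),\\
\cI[q]=e^{i\theta}\big(\alpha_1\ddot\mu+\alpha_3\mu\dot\theta+i\alpha_4\dot\mu\big)+4i\dot q\log\mu .
\end{gathered}
\end{equation}

\subsection{The Schr\"odinger wave emitted by a point source}

On $\R^4$ one has $e^{it\Delta}r^{-2}=r^{-2}(1-e^{ir^2/4t})$. For $p$ with $p(0)=0$ it follows that
\begin{equation}\label{eq:G}
G[p]:=\frac{8p(t)}{r^2}-8\int_0^te^{i(t-s)\Delta}r^{-2}\,\dot p(s)\,ds=\frac8{r^2}\int_0^te^{ir^2/4s}\,\dot p(t-s)\,ds
\end{equation}
solves the free Schr\"odinger equation in $r>0$. Put $\cK f(t)=\int_0^t\log(t-s)\dot f(s)\,ds$.

\begin{lem}\label{lem:source}
For $t\le1$ we have $\|G[p](t)-8\chi p(t)r^{-2}\|_{H^1}\lesssim\|\dot p\|_{L^2(0,t)}$. If $p\in C^2$ and $\dot p(0)=0$, then as $r\to0$
\[
G[p]=\frac{8p}{r^2}-4i\dot p\log r+\cL p+o(1),\qquad \cL p:=2i\cK\dot p+(i\alpha_0-\pi)\dot p ,
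\]
where $\alpha_0$ is a real constant.
\end{lem}

\begin{proof}
The function $v=G[p]-8pr^{-2}$ has Fourier transform $c|\xi|^{-2}\int_0^te^{-i(t-s)|\xi|^2}\dot p(s)\,ds$. Plancherel's theorem in the variable $|\xi|^2$ gives $\|\nabla v\|_2\lesssim\|\dot p\|_{L^2}$. Also $(1-\chi)r^{-2}\in\dot H^1$. Low frequencies are controlled by $|\widehat{G[p]}|\lesssim\|\dot p\|_{L^1}$ and $\chi r^{-2}\in L^1$. This proves the bound.

An integration by parts in \eqref{eq:G} gives
\[
v=2\int_0^t\Theta\Big(\frac{r^2}{4s}\Big)\ddot p(t-s)\,ds,\qquad \Theta(x)=\int_x^\infty\frac{e^{iy}-1}{y^2}\,dy .
\]
As $x\to0$ we have $\Theta(x)=-i\log x-\frac\pi2+ic+o(1)$ with $c$ real. Dominated convergence now yields the expansion.
\end{proof}

The substitution $s=t/y$ in \eqref{eq:G} gives $G[\eps]=8\gamma\eps r^{-2}\int_1^\infty e^{iyr^2/4t}(1-y^{-1})^{\gamma-1}y^{-2}\,dy$. We may integrate by parts $\lfloor\gamma\rfloor-2$ times without boundary terms. Hence
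\begin{equation}\label{eq:Gdecay}
|\partial_t^a\partial_x^\beta G[\eps]|\le t^{-C}\eps\,(t/r^2)^{\gamma/2}=t^{-C}\eps^{3/2}r^{-\gamma}\qquad(r\ge\sqrt t).
\end{equation}

\subsection{The choice of the radiation}

For $q=\eps$, the singular terms of $G[q]$ and $F[q]$ agree, but their constant terms do not. The radiation makes up the difference.

\begin{lem}\label{lem:rad}
For large $\gamma$ there is $z_0$ with $\|z_0\|_{H^5}\le\gamma^{-1}$, such that the solution $(z,n_z)$ of \eqref{eq:Z} with data $(z_0,0,0)$ at $t=0$ has the following properties.
\begin{enumerate}
\item For given $a,s$ and large $\gamma$, $\partial_t^a(z,n_z)$ is continuous in $H^s$ up to $t=0$.
\item $|\partial_t^a\partial_x^\beta(z,n_z)|\le t^{-C}(t+r^2)^\gamma$ for $r\le1$, with the conventions of section 4.
\item $z(t,0)=\cI[\eps]-\cL\eps+\cO(\eps^2)$.
\end{enumerate}
\end{lem}

The proof is in section \ref{sec:tech}. We split off the value at the origin and linearize around the rest:
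\[
U_0=\chi\cdot(z,n_z)(t,0),\qquad U_*=(z_*,n_*)=(z,n_z)-U_0,\qquad \cP_*=\cP+\cB(U_*,\cdot).
\]
Radial functions satisfy $f(r)-f(0)=\frac{r^2}2\int_0^1(\sigma-\sigma^3)(\Delta f)(\sigma r)\,d\sigma$. Therefore $r^{-2}U_*$ also has property (1), and
\begin{equation}\label{eq:Ustar}
U_0,\ \cP_*U_0\in\cC^{1,0},\qquad U_*\in\cC^{0,2},\qquad U_*\in\cC^{1,2}\ \text{ on }\{r\le\sqrt t\}.
\end{equation}

\subsection{Comparison of the inner profile with its far field}

\begin{lem}\label{lem:match}
Let $q$ be admissible and $p=\cO(\eps^k)$, $k\ge\frac32$. Set
\[
\Rem[q]=\cZ(I[q])+\cB(U_*,I[q])-\chi^c\,\cP_*F[q].
\]
Then $I[q]\in\cC^{1,-2}$, $\Rem[q]\in\cC^{2,-2}$, and
\[
I[q+p]-I[q]\in\cC^{k,-2},\qquad \Rem[q+p]-\Rem[q]\in\cC^{k+1,-2}.
\]
\end{lem}

\begin{proof}
The formula for $Q$ and \eqref{eq:Aasymp} give
\begin{equation}\label{eq:blocks}
\chi\bQ\in\cC^{1,-2},\quad \chi\Phi\in\cC^{1,0},\quad \chi\bQ-\chi^cF^0\in\cC^{2,-3},\quad \chi\Phi-\chi^cF^1\in\cC^{2,-1}.
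\end{equation}
On $0<r\le1$ we have $\cP F=DF^1$, because $\Delta\log r=2r^{-2}$. So there, by \eqref{eq:Phi},
\[
\Rem=\big[D\Phi-\chi^cDF^1\big]+\tfrac12\cB(\Phi,\Phi)+\big[\cB(U_*,I)-\chi^c\cB(U_*,F)\big].
\]
Commuting $\chi^c$ with $D$ and with $\cB(U_*,\cdot)$ produces terms of class $\cC^{1,-1}$ supported in $r\le2\eps$. These lie in $\cC^{2,-2}$. The other terms lie in $\cC^{2,-2}$ by \eqref{eq:rules}, \eqref{eq:Ustar} and \eqref{eq:blocks}. On $r\ge1$ we have $\Rem=\cP_*(I-F)+\frac12\cB(I,I)$, which is of order $\eps^2$.

For the differences, replace $q$ by $q+\sigma p$ with $0\le\sigma\le1$, and differentiate in $\sigma$. Both $\partial_\sigma\mu/\mu$ and $\partial_\sigma\theta$ are $\cO(\eps^{k-1})$. Hence $\partial_\sigma$ improves $F$ and each expression in \eqref{eq:blocks} by the factor $\eps^{k-1}$, and the same argument applies.
\end{proof}

\section{Solving the modulation equation}\label{sec:mod}

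Let $H_0^A$ be the space of $f\in H^A(0,t_1)$ whose derivatives of order less than $A$ vanish at $t=0$, normed by $\|\partial_t^Af\|_{L^2(0,t_1)}$. In this section $A\ge2$, $\gamma$ is large in terms of $A$, and implicit constants depend on $A,\gamma$ but not on the small time $t_1$.

\subsection{The linear propagator around the radiation}

\begin{lem}\label{lem:outer}
Suppose that the time derivatives of $E$ of order less than $A$ vanish at $t=0$. Then $\cP_*(w,y)=E$ has a unique solution with zero Cauchy data, and
\[
\sup_{t\le t_1}\|\partial_t^A(w,y)\|_{H^1\times L^2}+\|w(\cdot,0)\|_{H_0^A}\lesssim\|\partial_t^AE\|_{L^1(0,t_1;\,H^1\times H^{-1})}
\]
whenever the right side is finite. Here $w(\cdot,0)$ is the limit of the values at $x=0$ of spatial mollifications of $w$.
\end{lem}

\begin{proof}
Put $w=w'+(1-\Delta)^{-1}(z_*y)$. The system becomes
\[
(i\partial_t+\Delta)w'=E_1-n_*w-(1+i\partial_t)(1-\Delta)^{-1}(z_*y),\qquad
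\Box y=E_2+2\Delta\Re(\bar z_*w).
\]
For $(w',y,\partial_ty)\in H^1\times L^2\times H^{-1}$ this is a bounded perturbation of the free flow, with coefficients of class $C^A$ in $t$. Duhamel's formula and Gronwall's inequality give existence, uniqueness and the first bound.

For radial $f$ we have $(e^{it\Delta}f)(0)=c\int_0^\infty e^{-it\sigma}\hat f(\sqrt\sigma)\,\sigma\,d\sigma$. Its $L^2_t$ norm is a multiple of $\|\nabla f\|_2$. With Minkowski's inequality this bounds $w'(\cdot,0)$. Finally $|(1-\Delta)^{-1}(z_*y)(0)|\lesssim\|r^{-2}z_*\|_2\|y\|_2$, and likewise for time derivatives.
\end{proof}

Time derivatives can be exchanged for spatial regularity as follows. The proof is in section \ref{sec:tech}.

\begin{lem}\label{lem:reg}
Let $X=(w,y)$ be $\cO(\eps^k)$ in $H^1\times L^2$, and let $\cP_*X=E$ or $\cP X=E$. Suppose that $E$ is of class $\cC^{k,0}$ on $r\ge1$ and that
\[
|\partial_t^a\partial_x^\beta E_1|+r|\partial_t^a\partial_x^\beta E_2|\le t^{-C}\eps^kr^{-\frac12-|\beta|}\qquad(0<r\le2).
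\]
Then $w$ is continuous, and $X-\chi\cdot(w(t,0),0)$ is of class $\cC^{k,1/2}$ on $r\ge\eps$.
\end{lem}

\subsection{Main statement on the linearized matching problem}

Let $\cI'$ and $F'$ be the real-linear derivatives of $\cI$ and $F$ at $q=\eps$.

\begin{prop}\label{prop:mod}
Let $k\ge1$ and $E\in\cC^{k,0}$. There are $p=\cO(\eps^k)$ and $X$, of class $\cC^{k,1/2}$ on $r\ge\eps$, with $\cP_*(F'p+X)=E$ in $r>0$.
\end{prop}

\begin{proof}
\textbf{Step 1}: \emph{reduction to an equation for $p$.}
Given $p$ with $\dot p\in H_0^A$ and $p(0)=0$, use Lemma \ref{lem:outer} to solve
\[
\cP_*(w,y)=E-\cB\big(U_*,(G[p],0)\big),\qquad\text{and set}\quad X=(G[p]+w,\,y)-F'p .
\]
Then $\cP_*(F'p+X)=E$ in $r>0$. Write $w(t,0)=g+\cR p$, where $g$ is the contribution of $E$. Since $E=\cO(\eps^k)$ in $H^1\times L^2$, we have $g=\cO(\eps^k)$. Lemmas \ref{lem:source} and \ref{lem:outer}, together with the regularity of $r^{-2}U_*$, give
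\[
\|\cR p\|_{H_0^A}\lesssim t_1\|\dot p\|_{H_0^A}.
\]
By Lemma \ref{lem:source}, the condition $X_1(t,0)=0$ is the \emph{modulation equation}
\begin{equation}\label{eq:mod}
\boxed{\;\cI'p-\cL p=g+\cR p.\;}
\end{equation}

\textbf{Step 2}: \emph{solution of \eqref{eq:mod}.}
Write $p=p_1+ip_2$ and $\partial_t^{-1}=\int_0^t$. The variations of $\mu$ and $\theta$ are $p_1$ and $p_2/\eps$. So \eqref{eq:far} gives
\[
\cI'p-\cL p=\big(\alpha_1\ddot p_1+\pi\dot p_1+\cK_1\dot p_2\big)+i\big(\pi\dot p_2+\kappa t^{-2}p_2+\cK_2\dot p_1\big),
\]
where $\kappa=\alpha_1\gamma(\gamma-1)>0$ and
\begin{align*}
\cK_1&=\alpha_3+\alpha_0-4\gamma\log t+2\cK-(\alpha_3+\alpha_4)\gamma\,t^{-1}\partial_t^{-1},\\
\cK_2&=\alpha_4-\alpha_0+4\gamma\log t-2\cK+4\gamma\,t^{-1}\partial_t^{-1}.
\end{align*}
With $f=\Re(g+\cR p)-\pi\dot p_1-\cK_1\dot p_2$, equation \eqref{eq:mod} is equivalent to
\begin{equation}\label{eq:mod2}
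\dot p_1=\alpha_1^{-1}\partial_t^{-1}f,\qquad
\pi\dot p_2+\kappa t^{-2}p_2=\Im(g+\cR p)-\alpha_1^{-1}\cK_2\partial_t^{-1}f .
\end{equation}
We use two elementary facts, proved in section \ref{sec:tech}.

\begin{lem}\label{lem:small}
The operators $\partial_t^{-1}$, $\partial_t^{-1}\cK_1$, $\cK_2\partial_t^{-1}$ and $\cK_2\partial_t^{-1}\cK_1$ have norm $O(t_1^{1/2})$ on $H_0^A$. For $h\in H_0^A$, the solution of $\pi\dot v+\kappa t^{-2}v=h$ with $v(0)=0$ obeys $\|\dot v\|_{H_0^A}\lesssim\|h\|_{H_0^A}$.
\end{lem}

Thus \eqref{eq:mod2} is a fixed point equation for $\dot p\in H_0^A$ whose linear part has norm $O(t_1^{1/2})$. For small $t_1$ it has a unique solution, and
\[
\|\dot p\|_{H_0^A}\lesssim\|g\|_{H_0^A}\le t_1^{-C}\eps(t_1)^k .
\]
All operators involved are causal, so by uniqueness $p$ depends neither on $t_1$ nor on $A$. Evaluating at $t=t_1$ gives $p=\cO(\eps^k)$.

\textbf{Step 3}: \emph{bounds for $X$.}
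By Lemmas \ref{lem:source} and \ref{lem:outer}, $X=\cO(\eps^k)$ in $H^1\times L^2$. In $r>0$ we have $\cP_*X=E-\cP_*F'p$. The last term has only a logarithmic singularity, since $r^{-2}U_*$ is regular. The equation then holds on all of $\R^4$: in the first component both sides lie in $H^{-1}$, and in the second we use $z_*(F'p)_1\in H^2$. Lemma \ref{lem:reg} and $X_1(t,0)=0$ complete the proof.
\end{proof}

\section{Approximate solutions of high order}\label{sec:approx}

\begin{prop}\label{prop:approx}
For every $k$ there are an admissible $q$ and $V\in\cC^{1,1/2}$ such that
\[
U=U_*+I[q]+V\qquad\text{satisfies}\qquad \cZ(U)\in\cC^{k,-2}.
\]
\end{prop}

\begin{proof}
For any $U$ of this form,
\begin{equation}\label{eq:ZU}
\cZ(U)=\cZ(U_*)+\Rem[q]+\chi^c\cP_*F[q]+\cP_*V+\cB(I[q],V)+\tfrac12\cB(V,V).
\end{equation}
If $X$ is of class $\cC^{k,1/2}$ on $r\ge\eps$, then $[\cP_*,\chi^c]X$ lies in $\cC^{k,-3/2}$ and is supported in $r\le2\eps$. Together with \eqref{eq:rules}, this shows that
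\begin{equation}\label{eq:gain}
[\cP_*,\chi^c]X,\qquad \cB(\cC^{1,-2},\cC^{k,1/2}),\qquad \cB(\cC^{k,-2},\cC^{1,1/2})\qquad\text{all lie in }\cC^{k+1/2,-2}.
\end{equation}

\textbf{Step 1}: \emph{the case $k=\frac32$.}
Take $q=\eps$ and $X=(G[\eps],0)+U_0-F[\eps]$. Then $\cP X=\cP U_0-\cP F[\eps]$, and $X_1(t,0)=\cO(\eps^2)$ by Lemmas \ref{lem:source} and \ref{lem:rad}. By Lemma \ref{lem:reg}, $X$ is of class $\cC^{1,1/2}$ on $r\ge\eps$. Let $V=\chi^cX$.

Since $U_*+U_0$ is an exact solution, $\cZ(U_*)=-\cP_*U_0-\frac12\cB(U_0,U_0)$. By \eqref{eq:Ustar} this equals $-\chi^c\cP_*U_0$ modulo $\cC^{2,-2}$. Hence \eqref{eq:ZU}, \eqref{eq:gain} and Lemma \ref{lem:match} give, modulo $\cC^{3/2,-2}$,
\[
\cZ(U)\equiv\chi^c\cP_*\big(F[\eps]+X-U_0\big)=\chi^c\,\cB\big(U_*,(G[\eps],0)\big).
\]
On $\eps\le r\le\sqrt t$ the two arguments of $\cB$ are of class $\cC^{1,2}$ and $\cC^{1,-2}$, so the result is of class $\cC^{2,-1}$. On $r\ge\sqrt t$ the derivatives of $U_*$ are bounded by $t^{-C}\min\{1,r\}^{2\gamma}$, and \eqref{eq:Gdecay} applies. Thus $\cZ(U)\in\cC^{3/2,-2}$.

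\textbf{Step 2}: \emph{the elliptic correction.}
Suppose $\cZ(U)\in\cC^{k,-2}$ with $k\ge\frac32$. Apply Lemma \ref{lem:elliptic} with $E=-\cZ(U)$, and add the resulting $X\in\cC^{k,0}\subset\cC^{1,1/2}$ to $V$. On $r\le1$ the new error is
\[
DX+\cB\big(U_*+\Phi+V+\tfrac12X,\,X\big),
\]
and on $r\ge1$ every term is of order $\eps^k$. By \eqref{eq:rules} the new error, which we call $E$, lies in $\cC^{k,0}$.

\textbf{Step 3}: \emph{the outer correction.}
By Proposition \ref{prop:mod}, solve $\cP_*(F'p+X)=-E$. Replace $q$ by the admissible $q+p$, and $V$ by $V+\chi^cX$. We have
\[
F[q+p]-F[q]-F'p=\chi\cdot\big(\cO(\eps^{k+1/2}),0\big).
\]
So by \eqref{eq:ZU}, \eqref{eq:gain} and Lemma \ref{lem:match}, the new error equals
\[
E+\chi^c\cP_*(F'p+X)=(1-\chi^c)E\in\cC^{k+2,-2}
\]
modulo $\cC^{k+1/2,-2}$. Steps 2 and 3 have raised $k$ by $\frac12$, and we repeat them finitely often.
\end{proof}

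\section{The final correction I; a monotone functional}\label{sec:mono}

\subsection{The equations for the correction}

Let $K\ge1$ be a constant, to be fixed in section \ref{sec:final}. Take $U=(\Psi,N)$ from Proposition \ref{prop:approx} with $k=K+25$, and put $e=\cZ(U)_1$, $f=\int_0^t\cZ(U)_2\,ds$.

In sections \ref{sec:mono}--\ref{sec:final}, $\gamma$ is large in terms of $K$, and $t\le t_0(K,\gamma)$. \emph{Constants do not depend on $K$ or $\gamma$} unless this is indicated. The symbol $o(1)$ denotes a quantity which becomes as small as we wish on taking $\gamma$ large and then $t_0$ small. By the definition of the classes, for $a\le5$,
\begin{equation}\label{eq:crude}
\|\partial_t^a(e,f)\|_{H^{20}}\le\mu^{K+2},\qquad \|\partial_t^aU\|_\infty\le\mu^{-3},\qquad \|\partial_t^aU\|_{H^{20}}\le\mu^{-21}.
\end{equation}
The pair $(\psi,n)=(\Psi+u,N+m)$ solves \eqref{eq:Z} if $Y=(u,m,\phi)$ solves
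\begin{equation}\label{eq:Y}
\begin{aligned}
\partial_tu&=i(\Delta u+\cN+e),&\qquad \cN&=Nu+m\Psi+mu,\\
\partial_tm&=\Delta\phi+f,\qquad \partial_t\phi=m-\cM,&\qquad \cM&=2\Re(\bar\Psi u)+|u|^2 .
\end{aligned}
\end{equation}
Conversely, a solution of \eqref{eq:Z} with $\partial_tm=f$ at some time yields a solution of \eqref{eq:Y} with $\phi=0$ at that time. We only consider solutions of class $\cX^{19}$, for which the computations below are justified.

Put $T=t/\gamma$, $b=\mu/T$ and $\omega=\dot\mu/\mu$. Since $q$ is admissible, for $j\le3$ we have
\begin{equation}\label{eq:params}
T^j\partial_t^j\mu=(1+o(1))\mu,\qquad |\partial_t^j\theta|+T|\log\mu|+\mu T^{-10}=o(1).
\end{equation}
Let $\eta=\chi(r/\delta T)$, where $\delta\in(0,1)$ is an absolute constant chosen below. On pairs define
\[
\Lambda X=(X_1,2X_2)+x\cdot\nabla X,\qquad \cD X=\partial_tX+\eta\big(\omega\Lambda X-\dot\theta\,(iX_1,0)\big),\qquad \langle X\rangle=\rho^{-1}|X_1|+|X_2| .
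\]
The operator $\cD$ follows the motion of the bubble, in that $\cD\bQ=(1-\eta)\partial_t\bQ$. Write $U=\bQ+\chi\Phi+U'$, where $U'=U_*+V-(1-\chi)\bQ$. The formula for $\Phi$ and \eqref{eq:params} give
\begin{equation}\label{eq:Phibound}
\langle\chi\Phi\rangle+T\langle\cD(\chi\Phi)\rangle\lesssim\mu T^{-2}\rho^{-1}.
\end{equation}
Next we use $V\in\cC^{1,1/2}$, the bound $\|z_0\|_{H^5}\le\gamma^{-1}$, and the regularity of $r^{-2}U_*$. They give
\begin{equation}\label{eq:Uprime}
\sup_{r\le2}\,\langle X\rangle+\|X\|_{L^4\times L^2}=o(1)\qquad\text{for }X=U'\text{ and }X=T\cD U' .
\end{equation}

\subsection{Introducing the norm}

We need the following classical fact; see \cite{BE}. The problem $-\Delta v=\sigma W^2v$ has an orthogonal basis of eigenfunctions in $\dot H^1_{rad}(\R^4)$. The eigenvalues $\sigma=1,3,6,\dots$ are simple, and the first two eigenfunctions are $W$ and $\Lambda W$. Indeed, stereographic projection turns the eigenfunctions into the zonal harmonics on $S^4$, with $2\sigma=(j+1)(j+2)$.

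Define $\zeta=\zeta_1+i\zeta_2\in\mathbb C$, $\ell\in\R$ and functions $g,h$ by
\begin{equation}\label{eq:decomp}
\begin{gathered}
e^{-i\theta}u=\zeta\sW+\ell\Lambda\sW+g,\qquad m=2\sW(\ell\Lambda\sW+\Re g)+h,\\
\int\sW^3g=0,\qquad \int\sW^2\Lambda\sW\,\Re g=0 .
\end{gathered}
\end{equation}
We use the energy norm and a weaker norm,
\begin{gather*}
|Y|^2=\|\nabla u\|_2^2+\|m\|_2^2+\|\nabla\phi\|_2^2,\\
\|Y\|^2=\|\nabla g\|_2^2+\|h\|_2^2+\|\nabla\phi\|_2^2+b^2(|\zeta|^2+\ell^2).
\end{gather*}
Thus $b|Y|\lesssim\|Y\|\lesssim|Y|$. The bound $\sW+|\Lambda\sW|\lesssim\mu(\mu+r)^{-2}$ and its analogue for derivatives, with the Hardy and Sobolev inequalities for $g$, give
\begin{gather}
\big\||\nabla u|+r^{-1}|u|+|m|\big\|_{L^2(r\ge\delta T)}+\|u\|_{L^4(r\ge\delta T)}\lesssim\delta^{-1}\|Y\|,\label{eq:ext}\\
\int_{r\le2T}|u|^2+r^2|\nabla u|^2\lesssim T^2|\log\mu|\,\|Y\|^2,\qquad \int_{r\le2}|u|^2+\rho^2m^2\lesssim\|Y\|^2,\label{eq:int}\\
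\int_{r\le2}\frac{\mu}{T^2\rho}\big(|u|^2+\rho^2m^2\big)\lesssim b^2(|\zeta|^2+\ell^2)+o(1)\|Y\|^2 .\label{eq:core}
\end{gather}
Four linear functionals of $Y$ will be needed:
\[
M=\int m\sW^2,\qquad J=\int m\sW\Lambda\sW,\qquad P=\mu\int\phi\,\Delta(\sW^2),\qquad \Sigma=\Im\int\eta\bar Qu .
\]
By \eqref{eq:decomp}, $M=\int h\sW^2$ and $J=2\ell\|W\Lambda W\|_2^2+O(\|h\|_2)$. Also $\|\eta Q\|_2^2\lesssim\mu^2|\log\mu|$. Hence
\begin{equation}\label{eq:scalars}
|M|+|P|+b|J|\lesssim\|Y\|,\qquad |\Sigma|=o(1)\mu\|Y\|,\qquad b|\ell|\lesssim b|J|+o(1)\|Y\| .
\end{equation}

\subsection{The quadratic part of the energy}

For a pair $X$ set
\[
B_X=\int X_2|u|^2+2m\Re(\overline{X_1}u),\qquad\text{and let}\qquad \cQ=\|\nabla u\|_2^2+\tfrac12\|m\|_2^2-B_U .
\]

\begin{lem}\label{lem:coercive}
We have $|\cQ+2\zeta_1M|\lesssim\|Y\|^2$, $|B_{\cD U}|\lesssim_\delta\omega\|Y\|^2$, and
\[
\cQ+2\zeta_1M\ge\tfrac12\|\nabla g\|_2^2+\tfrac12\|h\|_2^2+32\pi^2\alpha_1b^2|\zeta|^2-Cb|J|\,\|Y\|-o(1)\|Y\|^2 .
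\]
\end{lem}

\begin{proof}
\emph{(1): contribution of $\bQ$.} Write $e^{-i\theta}u=v_1+iv_2$ and $g=g_1+ig_2$. Then $m-2\sW v_1=h-2\zeta_1\sW^2$, and
\begin{align*}
\|\nabla u\|_2^2+\tfrac12\|m\|_2^2-B_{\bQ}
&=\int v_1L_+v_1+v_2L_-v_2+\tfrac12(m-2\sW v_1)^2\\
&=\int\big(g_1L_+g_1+g_2L_-g_2+\tfrac12h^2\big)-2\zeta_1M .
\end{align*}
Here the terms $\mp2\zeta_1^2\int W^4$ have cancelled. The spectral fact gives $\int g_1L_+g_1\ge\frac12\|\nabla g_1\|_2^2$ and $\int g_2L_-g_2\ge\frac23\|\nabla g_2\|_2^2$.

\emph{(2): contribution of $U'$.} The integrand of $B_X$ is at most $2\langle X\rangle(|u|^2+\rho^2m^2)$ in absolute value. Use this on $r\le2$ and H\"older's inequality on $r\ge2$. By \eqref{eq:Uprime}, \eqref{eq:ext} and \eqref{eq:int}, $B_{U'}=o(1)\|Y\|^2$.

\emph{(3): contribution of $\chi\Phi$.} Split $(u,m)$ into $(\zeta Q,0)$ and a remainder, and apply \eqref{eq:core} to each part. By \eqref{eq:Phibound} and the Cauchy-Schwarz inequality,
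\[
B_{\chi\Phi}=|\zeta|^2\int\chi\Phi_2\sW^2+O(b|\ell|\,\|Y\|)+o(1)\|Y\|^2 .
\]
By Lemma \ref{lem:sign} and \eqref{eq:params} the integral equals $-(32\pi^2\alpha_1+o(1))b^2$. With \eqref{eq:scalars} this proves both assertions on $\cQ$.

The same estimates bound $B_{\cD U'}$ and $B_{\cD(\chi\Phi)}$. Finally, $\cD\bQ$ is supported in $r\ge\delta T$ and is $O(\omega)$ in $L^4\times L^2$, so \eqref{eq:ext} bounds $B_{\cD\bQ}$.
\end{proof}

\subsection{The monotonicity formula}

With constants $C_0,C_1$ to be chosen, define
\begin{align*}
\cH&=\cQ+\tfrac12\|\nabla\phi\|_2^2-\int m|u|^2,&
\cV&=\Im\int\eta\,\bar u\,x\cdot\nabla u-\int\eta\,m\Lambda\phi,\\
\cE&=\cH-\omega\cV+\dot\theta\int\eta|u|^2+C_0b^2J^2,&
\cG&=\|\nabla(W^2)\|_2^{-2}\,\mu MP+C_1M\Sigma,
\end{align*}
and finally
\[
\boxed{\;\cF=\mu^{-2K}\big(\cE-(2K+2)\,\omega\,\cG\big).\;}
\]

\begin{prop}\label{prop:mono}
There are absolute constants $\delta,C_0,C_1,K_0$ with the following property. If $K\ge K_0$ and $Y$ solves \eqref{eq:Y} with $|Y|\le\mu^3$, then
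\[
\|Y\|^2\lesssim\mu^{2K}\cF+2\zeta_1M\lesssim\|Y\|^2,\qquad \dot\cF\le-\omega\mu^{-2K}\|Y\|^2+\mu^2 .
\]
\end{prop}

\begin{proof}
The hypothesis gives $|Y|^2=o(1)\|Y\|$ and $|Y|^3=o(1)\|Y\|^2$. In Steps 2 and 3 we omit the terms containing $e$ or $f$. They are restored in Step 4.

\textbf{Step 1}: \emph{lower bound for $\cE$.}
By \eqref{eq:int}, the first integral in $\cV$ and $\int\eta|u|^2$ are $o(1)T\|Y\|^2$. By Hardy's inequality and \eqref{eq:decomp}, the second integral in $\cV$ is bounded by
\[
C\|r\eta m\|_2\|\nabla\phi\|_2\le C\big(\delta T\|Y\|+\mu|\ell|\big)\|Y\|,
\]
with $C$ independent of $\delta$. Hence $\omega|\cV|\le(C\delta+o(1))\|Y\|^2+Cb|J|\,\|Y\|$. Now use Lemma \ref{lem:coercive}, \eqref{eq:scalars} and Young's inequality, and fix $\delta$ small. We obtain absolute constants $c_0,C'>0$, independent of $C_0$, such that
\begin{equation}\label{eq:Ecoer}
c_0\|Y\|^2+(C_0-C')b^2J^2\le\cE+2\zeta_1M\lesssim_{C_0}\|Y\|^2 .
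\end{equation}
Since $|\cG|\lesssim_{C_1}\mu\|Y\|^2$ by \eqref{eq:scalars}, the first assertion follows once $C_0\ge C'$.

\textbf{Step 2}: \emph{the derivative of $\cE$.}
System \eqref{eq:Y} is Hamiltonian with energy $\cH$, so $\dot\cH=-B_{\partial_tU}$. Let $\vartheta=r\partial_r\eta$. Apart from the terms in which $\partial_t$ falls on $\eta$, integration by parts gives
\begin{align*}
\dot\cV={}&\int2(\eta+\vartheta)|\nabla u|^2+\nabla(4\eta+\vartheta)\cdot\Re(\bar u\nabla u)+\big(\eta+\tfrac12\vartheta\big)\big(m^2-2m\Re(\bar\Psi u)\big)\\
&+B_{\eta x\cdot\nabla U}-\int(3\eta+\vartheta)m|u|^2-\int\eta\,\Delta\phi\,\Lambda\phi .
\end{align*}
The terms with $\partial_t\eta$ are $O(\|Y\|^2)$ as in Step 1, since $|\partial_t\eta|\lesssim T^{-1}$. The last integral is $O(\|\nabla\phi\|_2^2)$, by integration by parts and Hardy's inequality. Both $1-\eta$ and $\vartheta$ are supported in $r\ge\delta T$, and $\|U\|_{L^4\times L^2}\lesssim1$. So \eqref{eq:ext} yields
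\[
\dot\cV=2\cQ+B_{\eta\Lambda U}+O(\|Y\|^2).
\]
In the same way,
\[
\frac d{dt}\int\eta|u|^2=B_{(i\eta\Psi,0)}+\int\big(2\nabla\eta\cdot\Im(\bar u\nabla u)+\partial_t\eta\,|u|^2\big)=B_{(i\eta\Psi,0)}+O(\|Y\|^2).
\]
Also $|\dot J|\lesssim\mu^{-1}\|\nabla\phi\|_2+\omega\|m\|_2\lesssim\mu^{-1}\|Y\|$, so the derivative of $b^2J^2$ is $O(\omega\|Y\|^2)$. The terms $\dot\omega\cV$ and $\ddot\theta\int\eta|u|^2$ obey the same bound. The three $B$-terms add up to $-B_{\cD U}$. By Lemma \ref{lem:coercive},
\begin{equation}\label{eq:Edot}
\dot\cE=-B_{\cD U}-2\omega\cQ+O_{C_0}(\omega\|Y\|^2)=4\omega\zeta_1M+O_{C_0}(\omega\|Y\|^2).
\end{equation}

\textbf{Step 3}: \emph{the derivative of $\cG$.}
We claim that
\begin{equation}\label{eq:odes}
\mu\dot M=P-2\dot\mu J,\qquad \mu\dot P=2\|\nabla(W^2)\|_2^2\,\zeta_1+O(\|Y\|),\qquad \dot\Sigma=M+o(1)\|Y\| .
\end{equation}
The first identity follows directly from \eqref{eq:Y}. For the second, insert
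\[
\partial_t\phi=-2\zeta_1\sW^2+h-2\Re\big(\overline{(\Psi-Q)}u\big)-|u|^2
\]
into $\mu^2\int\partial_t\phi\,\Delta(\sW^2)$. The first term gives the main term. The function $\mu^2\Delta(\sW^2)$ is $O(1)$ in $L^2$ and $O(\mu)$ in $L^{4/3}$, and $\|\Psi-Q\|_\infty\lesssim1$. So the other terms contribute $O(\|h\|_2+\mu|Y|+|Y|^2)$. Differentiating the weight in $P$ contributes $O(b\|\nabla\phi\|_2)$.

For the third identity, use $\Delta Q+\sW^2Q=0$ to write
\begin{align*}
\dot\Sigma={}&M-\int(1-\eta)\sW^2m+\Re\int u\,\big(2\nabla\eta\cdot\nabla\bar Q+\bar Q\Delta\eta\big)\\
&+\Re\int\eta\bar Q\big((N-\sW^2)u+(\Psi-Q)m\big)+\Im\int\partial_t(\eta\bar Q)\,u+\Re\int\eta\bar Qmu .
\end{align*}
The two integrals in the first line are $O(b\|Y\|)$ by \eqref{eq:ext}. The next two are $O(\mu T^{-2}|\log\mu|\,\|Y\|)$, by \eqref{eq:int} and $\langle U-\bQ\rangle\lesssim T^{-2}$. The last is $O(|Y|^2)$. This proves \eqref{eq:odes}.

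Since $P(P-2\dot\mu J)\ge-\dot\mu^2J^2$, \eqref{eq:odes} and \eqref{eq:scalars} give
\[
\dot\cG\ge2\zeta_1M-C''b^2J^2-C|M|\,\|Y\|+C_1M^2-o(1)\|Y\|^2,
\]
where $C$ and $C''$ are independent of $C_0,C_1$. Fix $C_1$ so large that
\begin{equation}\label{eq:Gdot}
\dot\cG-2\zeta_1M\ge-C''b^2J^2-\tfrac14c_0\|Y\|^2,
\end{equation}
and fix $C_0=C'+2C''$.

\textbf{Step 4}: \emph{conclusion.}
The omitted terms in $\dot\cE$ and $\omega\dot\cG$ are $O\big((\|e\|_{H^1}+\|f\|_2)(|Y|+\omega\|Y\|)\big)$. By \eqref{eq:crude} they are $O(\mu^{K+1}\|Y\|)$. Using \eqref{eq:Edot} and $|\cG|\lesssim\mu\|Y\|^2$, we find
\[
\mu^{2K}\dot\cF\le-2K\omega(\cE+2\zeta_1M)-(2K+2)\omega(\dot\cG-2\zeta_1M)+C\omega\|Y\|^2+C_K\mu^{K+1}\|Y\|,
\]
where $\dot\cG$ stands for the expression estimated in Step 3. By \eqref{eq:Ecoer}, \eqref{eq:Gdot} and $2K+2\le4K$, the first two terms are together at most $-Kc_0\omega\|Y\|^2$. The last term is at most $\omega\|Y\|^2+\mu^{2K+2}$. It suffices to take $K_0=\max\{1,(C+2)/c_0\}$.
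\end{proof}

\section{The final correction II; bounds for higher derivatives}\label{sec:higher}

In this section a subscript $j$ on $u,m,\phi,e,f,\cN,\cM$ denotes $\partial_t^j$. Set
\[
\sy_l=\sum_{j\le l}\big(\|u_j\|_{H^1}+\|m_j\|_2+\|\nabla\phi_j\|_2\big),\qquad \sx_l=\sum_{j\le l}\|u_j\|_2 .
\]

\begin{lem}\label{lem:higher}
There is an absolute constant $C_2$ such that the following holds for $K\ge C_2+4$. Let $Y$ solve \eqref{eq:Y} on $[t_1,t_2]\subset(0,t_0]$, with
\[
\|Y(t_1)\|_{H^{20}}\le\mu(t_1)^{K-21},\qquad \sy_4\le\mu^3,\qquad \int_{t_1}^{t_2}\omega\mu^{-2K}\|Y\|^2\,dt\le2 .
\]
Then $\sy_4\le\mu^{K-C_2}$ and $\|(u,m,\partial_tm)\|_{\cX^4}\le\mu^{-C_2}$ on $[t_1,t_2]$. At $t=t_1$, the bound for $\sy_4$ needs only the first hypothesis.
\end{lem}

\begin{proof}
The exponent $C$ is absolute and may change from line to line. By \eqref{eq:Y} and \eqref{eq:crude}, each time derivative at $t_1$ costs two spatial derivatives and a fixed power of $\mu^{-1}$. Hence $\sy_4(t_1)\le\mu(t_1)^{K-C}$.

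\textbf{Step 1}: \emph{time derivatives.}
We show $\sy_l\le\mu^{K-C}$ by induction on $l\le4$, with $\sy_{-1}=0$. First we claim
\begin{equation}\label{eq:xl}
\sx_l\le\mu^4\sy_l+\mu^{K-C}.
\end{equation}
For $l=0$ we integrate $\frac d{dt}\|u\|_2\le\|m\Psi\|_2+\|e\|_2\le\mu^{-C}\|Y\|+\mu^K$, using the third hypothesis and the monotonicity of $\mu$. For $l\ge1$, the equation and $L^{4/3}\subset H^{-1}$ give $\|u_l\|_{H^{-1}}\lesssim\mu^{-3}\sy_{l-1}+\mu^K$. Then \eqref{eq:xl} follows from $\|u_l\|_2^2\le\|u_l\|_{H^1}\|u_l\|_{H^{-1}}$.

Let $\mathsf E_l=\int|\nabla u_l|^2+\frac12m_l^2+\frac12|\nabla\phi_l|^2$. From \eqref{eq:Y},
\[
\dot{\mathsf E}_l=\int2\Re\big((\cN_l+e_l)\bar u_{l+1}\big)+\cM_lm_{l+1}+f_l(m_l-\cM_l).
\]
For $l\ge1$ write $\cN_l=nu_l+m_l\psi+\cN_l'$ and $\cM_l=2\Re(\bar\psi u_l)+\cM_l'$. The primed terms contain fewer than $l$ derivatives of each of $u$ and $m$. Put
\[
\mathsf A_l=\int n|u_l|^2+2m_l\Re(\bar\psi u_l)+2\Re\big((\cN_l'+e_l)\bar u_l\big)+\cM_l'm_l ,
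\]
and $\mathsf A_0=B_U+\int m|u|^2+2\Re\int e\bar u$. In $\frac d{dt}(\mathsf E_l-\mathsf A_l)$ all terms with $u_{l+1}$ or $m_{l+1}$ cancel.

Each remaining term, and each term of $\mathsf A_l$, is of one of three kinds. It may be cubic in $Y$, and then we estimate it in $L^2\times L^4\times L^4$. It may contain a derivative of $e$ or $f$. Or it is quadratic in $Y$, with a coefficient $\partial_t^aU$, $a\le5$, and at least one factor $u_j$. Hence, by \eqref{eq:crude} and \eqref{eq:xl},
\[
|\mathsf A_l|+\Big|\frac d{dt}(\mathsf E_l-\mathsf A_l)\Big|\lesssim\sy_l^3+\mu^{K-1}\sy_l+\mu^{-3}\sx_l\sy_l\lesssim\mu\sy_l^2+\mu^{2K-C}.
\]
Also $\sy_l^2\lesssim\mathsf E_l+\sx_l^2+\sy_{l-1}^2$. Integrating and absorbing $\mu\sy_l^2$, we get $\sup_{[t_1,t]}\sy_l\le\mu(t)^{K-C}$.

\textbf{Step 2}: \emph{spatial derivatives.}
For $0\le s\le4$ let
\[
\mathsf z_s=\sum_{j\le4-s}\big(\|u_j\|_{H^{s+1}}+\|m_j\|_{H^s}+\|\nabla\phi_j\|_{H^s}\big),
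\]
so that $\mathsf z_0=\sy_4$. For $s\ge1$, estimate in $H^{s-1}$ the right sides of
\[
\Delta u_j=-iu_{j+1}-\cN_j-e_j,\qquad \nabla m_j=\nabla\phi_{j+1}+\nabla\cM_j,\qquad \Delta\phi_j=m_{j+1}-f_j .
\]
The terms linear in $Y$ are $O(\mu^{-21}\mathsf z_{s-1})$. The quadratic terms are $O(\mathsf z_0\mathsf z_s)$, by the Leibniz rule, $H^1\subset L^4$ and interpolation. As $\mathsf z_0$ is small, $\mathsf z_s\lesssim\mu^{-21}\mathsf z_{s-1}+1$. Thus $\mathsf z_3+\mathsf z_4\le\mu^{-C}$, which controls the $\cX^4$ norm.
\end{proof}

\section{Construction of the solution}\label{sec:final}

Fix $K=\max\{K_0,C_2+4\}$, an absolute constant. Then take any sufficiently large $\gamma$, and finally $t_0$ small.

\begin{prop}\label{prop:shoot}
For every $t_1\in(0,t_0)$, system \eqref{eq:Y} has a solution on $[t_1,t_0]$ with $\sy_4\le\mu^4$ and $\|(u,m,\partial_tm)\|_{\cX^4}\le\mu^{-C_2}$.
\end{prop}

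\begin{proof}
For $|\sigma|\le1$ consider the data
\[
Y(t_1)=\sigma\mu^K(\chi Q,\,2\sW^2,\,0).
\]
They satisfy the first hypothesis of Lemma \ref{lem:higher}, and Lemma \ref{lem:local} provides a solution of class $\cX^{19}$. At time $t_1$ we have $\cV=J=P=\Sigma=0$, and $M$ has the sign of $\sigma$. Moreover
\[
\cF(t_1)=-\sigma^2(d_1+d_2\sigma),\qquad d_1=2\|W\|_4^4+o(1)>2,\qquad d_2=o(1),
\]
with $d_1,d_2$ independent of $\sigma$. So $\cF(t_1)\ge-1$ precisely on an interval $[\sigma_-,\sigma_+]$, where $-1<\sigma_-<0<\sigma_+<1$. Equality holds at the endpoints.

For $\sigma$ in this interval, let $t^*(\sigma)\le t_0$ be the supremum of the times up to which the solution exists and satisfies $\cF\ge-1$ and $\sy_4\le\mu^3$. Since $\cF(t_1)\le0$, Proposition \ref{prop:mono} gives
\[
\int_{t_1}^{t^*}\omega\mu^{-2K}\|Y\|^2\,dt\le2 .
\]
By Lemma \ref{lem:higher}, the two asserted bounds hold up to $t^*$. By Lemma \ref{lem:local}, the solution extends beyond $t^*$. It remains to find $\sigma$ with $t^*(\sigma)=t_0$.

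Suppose that there is none. Then $\cF(t^*)=-1$ for every $\sigma$. At any time $t\le t^*$ with $\cF=-1$, Proposition \ref{prop:mono} gives $\zeta_1M>0$. It also gives $\mu^{2K}\lesssim b^{-1}\|Y\|^2$, and therefore
\[
\dot\cF\le-c\,\omega b+\mu^2<0 .
\]
This transversality and continuous dependence on the data show that $t^*(\sigma)$ is continuous, and that $t^*(\sigma_\pm)=t_1$. Hence $\sigma\mapsto M(t^*(\sigma))$ is continuous and never zero on $[\sigma_-,\sigma_+]$. But it has opposite signs at the endpoints, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{prop:shoot} along a sequence $t_1\to0$. On each compact subinterval of $(0,t_0]$, the resulting solutions of \eqref{eq:Z} are bounded in $\cX^4$, and $\partial_t(\psi,n)$ is bounded in $H^3$. By the Arzel\`a-Ascoli theorem a subsequence converges in $H^3_{loc}$, locally uniformly in time. The limit $(\psi,n)$ is a radial solution of \eqref{eq:Z} on $(0,t_0]$. It lies in $H^5\times H^4\subset L^\infty\times L^\infty$ at each time, and
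\[
\|(\psi,n)-U\|_{H^1\times L^2}\le\mu^4 .
\]
Recall that $U=U_*+\chi\bQ+\chi\Phi+V$, and let $t\to0$. Then $U_*\to(z_0,0)$ in $H^1\times L^2$. The pair $\chi\Phi+V\in\cC^{1,0}$ tends to zero in that space. Since $\mu/\eps\to1$ and $\theta\to0$, also $\chi\bQ-(W_\lambda,W_\lambda^2)\to0$ in $\dot H^1\times L^2$. Hence
\[
(\tilde\psi,\tilde n)(t)\longrightarrow(z_0,0)\qquad\text{in }\dot H^1\times L^2 .
\]
By the Sobolev and H\"older inequalities,
\[
\|\tilde\psi\|_{H^1(r\le\sqrt t)}\lesssim\|\tilde\psi-z_0\|_{\dot H^1}+\|z_0\|_{H^1(r\le\sqrt t)}\longrightarrow0 .
\]
Finally $\|\nabla\psi\|_{L^2(r\le\sqrt t)}\to\|\nabla W\|_2>0$, so the solution blows up at $t=0$.
\end{proof}

\section{Technical details}\label{sec:tech}

\subsection{Local theory for regular data}

Much more is known \cite{CHN}, but the following is all we use.

\begin{lem}\label{lem:local}
For integers $s\ge4$, system \eqref{eq:Z} is locally well-posed in $\cX^s$. The solution persists in $\cX^s$ as long as its $\cX^4$ norm stays bounded.
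\end{lem}

\begin{proof}
Let $(i\partial_t+\Delta)w=E$ on an interval of length at most $1$ starting at $t_1$. Apply Duhamel's formula to $w$ and to $\partial_tw$, and recover $\Delta w$ from the equation. This gives
\[
\|w(t)\|_{H^{s+1}}+\|\partial_tw(t)\|_{H^{s-1}}\lesssim\|w(t_1)\|_{H^{s+1}}+\|E(t_1)\|_{H^{s-1}}+\int_{t_1}^t\|\partial_tE\|_{H^{s-1}} .
\]
Let $\mathsf n_s=\|(\psi,n,\partial_tn)\|_{\cX^s}+\|\partial_t\psi\|_{H^{s-1}}$. The tame product inequality and $H^3\subset L^\infty$ give
\[
\|\partial_t(n\psi)\|_{H^{s-1}}+\|\Delta|\psi|^2\|_{H^{s-1}}\lesssim\mathsf n_4\mathsf n_s .
\]
Together with the energy inequality for $\Box$, this yields a contraction among functions attaining the prescribed data. Gronwall's inequality gives persistence.
\end{proof}

\subsection{Proof of Lemma \ref{lem:rad}}

Implicit constants may depend on $\gamma$ here.

\textbf{Step 1}: \emph{the data.}
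The function $\varphi=\cI[\eps]-\cL\eps$ is a linear combination of $t^{\gamma-2}$, $t^{\gamma-1}$ and $t^{\gamma-1}\log t$. For $\sigma,r_0>0$, the formula for the Schr\"odinger kernel gives
\[
e^{it\Delta}\big(\chi(r/r_0)r^{2\sigma}\big)(0)=(4it)^{-2}\int_0^\infty e^{iy/4t}y^{\sigma+1}\chi(\sqrt y/r_0)\,dy=\Gamma(\sigma+2)(4it)^\sigma+O(t^\infty).
\]
This may be differentiated in $\sigma$. So there are complex constants $c_1,c_2,c_3$, independent of $r_0$, such that
\[
z_0=\chi(r/r_0)\big(c_1r^{2\gamma-4}+c_2r^{2\gamma-2}+c_3r^{2\gamma-2}\log r\big)
\]
satisfies $(e^{it\Delta}z_0)(0)=\varphi(t)+O(t^\infty)$. Choose $r_0$ so small that $\|z_0\|_{H^5}\le\gamma^{-1}$.

\textbf{Step 2}: \emph{vanishing at the origin.}
Let $s=\lfloor2\gamma\rfloor-8$. Then $z_0\in H^{s+4}$, and Lemma \ref{lem:local} gives a solution in $\cX^{s+3}$. By the equations, $\partial_t^a\partial_x^\beta(z,n_z)$ is continuous in $H^3$ whenever $2a+|\beta|\le s$. This proves (1).

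At $t=0$ these derivatives are polynomials without constant term in the derivatives of $z_0,\bar z_0$ of order at most $s$. So they vanish at $(t,x)=(0,0)$, and Taylor's formula gives
\begin{equation}\label{eq:taylor}
|\partial_t^a\partial_x^\beta(z,n_z)|\lesssim(\sqrt t+r)^{s-1-2a-|\beta|},\qquad 2a+|\beta|\le s-1 .
\end{equation}
This proves (2).

\textbf{Step 3}: \emph{the nonlinear contribution to $z(t,0)$.}
Let $0<\sigma<t$ and $E=(n_zz)(t-\sigma)$. Then $E$ is bounded in $W^{s,1}$. By \eqref{eq:taylor}, $|\partial^\beta E|\lesssim(\sqrt t+r)^{2s-2-|\beta|}$ for $|\beta|\le s-1$. Split $E=E'+E''$ with $E'=\chi(r/\sqrt t)E$. First,
\[
|(e^{i\sigma\Delta}E')(0)|\lesssim\|E'\|_{H^3}\lesssim t^{s-3}.
\]
For $E''$ integrate by parts $s-1$ times, using $e^{ir^2/4\sigma}=\frac{2\sigma}{ir}\partial_re^{ir^2/4\sigma}$. This gives
\[
|(e^{i\sigma\Delta}E'')(0)|\lesssim\sigma^{s-3}\sum_{j\le s-1}\int r^{j-2s+2}|\partial_r^jE''|\,dx\lesssim t^{s-3}.
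\]
By Duhamel's formula, $v(t)=z(t,0)-\varphi(t)$ is $O(t^{s-2})=O(t^{2\gamma-11})$. Moreover $v$ is of class $C^l$ up to $t=0$, where $l=\lfloor s/2\rfloor\ge\gamma-6$. Interpolation on an interval of length $t^3$ around $t$ yields
\[
|\partial_t^av|\lesssim t^{2\gamma-11-3a}+t^{3(l-a)}\qquad(a\le l).
\]
Thus $v=\cO(\eps^2)$, which is (3). \qed

\subsection{Proof of Lemma \ref{lem:reg}}

All memberships below are understood with bounds $\cO(\eps^k)$, and so include time derivatives. By hypothesis $E_1\in L^2\cap L^4$ and $E_2\in L^2$. The equations are
\[
\Delta w=E_1-i\partial_tw-n_*w-z_*y,\qquad \Delta y=E_2+\partial_t^2y+2\Delta\Re(\bar z_*w),
\]
with $U_*$ omitted in the case of $\cP$. They give successively $w\in H^2$, $y\in H^2$ and $\Delta w\in L^4$. Since $w$ is radial,
\[
|\partial_rw|\le r^{-3}\int_0^r|\Delta w|\,s^3\,ds\lesssim\|\Delta w\|_4 .
\]
So $w$ is bounded and Lipschitz. Subtracting $\chi\cdot(w(t,0),0)$ preserves the hypotheses, and we may assume $w(t,0)=0$.

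Let $\hat r=\min\{1,r\}$. Then $\hat r^{-5/2}w\in L^2$. Also $\hat r^{-3/2}y\in L^2$, because $H^2\subset L^p$ for all $2\le p<\infty$. These are the required bounds for $\beta=0$, with $\hat r$ in place of $\rho$. Now apply interior elliptic estimates on balls of radius $\hat r/2$, to the two equations in turn. Each round gains two spatial derivatives at the cost of the weight $\hat r^2$. As $\hat r\sim\rho$ on $r\ge\eps$, the lemma follows by induction. \qed

\subsection{Proof of Lemma \ref{lem:small}}

The Laplace transform shows that $\partial_t^{-1}$, $\partial_t^{-1}\cK=\cK\partial_t^{-1}$ and $\cK\partial_t^{-1}\cK$ are convolutions with polynomials in $\log t$. Hence they are finite sums of operators
\[
h\longmapsto t\,(\log t)^j\int_0^1\varkappa(\sigma)\,h(t\sigma)\,d\sigma,\qquad |\varkappa(\sigma)|\lesssim|\log(\sigma-\sigma^2)|^{C}.
\]
This class is stable under composition, on either side, with multiplication by $\log t$ and with $t^{-1}\partial_t^{-1}h=\int_0^1h(t\sigma)\,d\sigma$. It therefore contains the four operators of the lemma. Dilation by $\sigma\le1$ has norm at most $1$ on $H_0^A$. Multiplication by $t(\log t)^j$ has norm $O(t_1^{1/2})$, by the Leibniz rule and Hardy's inequality. This proves the first assertion.

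For the second, $v(t)=\pi^{-1}\int_0^te^{\frac\kappa\pi(\frac1t-\frac1s)}h(s)\,ds$. Substituting $\frac1s=\frac1t+\sigma$ gives
\[
t^{-2}v(t)=\frac1\pi\int_0^\infty e^{-\kappa\sigma/\pi}\,(1+t\sigma)^{-2}\,h\Big(\frac t{1+t\sigma}\Big)\,d\sigma .
\]
By the chain rule, the map $h\mapsto(1+t\sigma)^{-2}h(t/(1+t\sigma))$ has norm at most polynomial in $\sigma$ on $H_0^A$. Since $\kappa>0$, we get $\|t^{-2}v\|_{H_0^A}\lesssim\|h\|_{H_0^A}$. The equation then bounds $\dot v$. \qed

\begin{thebibliography}{99}

\bibitem{BE} G. Bianchi and H. Egnell, \emph{A note on the Sobolev inequality}, J. Funct. Anal. 100 (1991), 18--24.

\bibitem{CHN} T. Candy, S. Herr and K. Nakanishi, \emph{The Zakharov system in dimension $d\ge4$}, J. Eur. Math. Soc. 25 (2023), 3177--3228.

\bibitem{CN} T. Candy and K. Nakanishi, \emph{Scattering for the 4D Zakharov system below the ground state}, arXiv:2606.19634.

\bibitem{CMM} R. C\^ote, Y. Martel and F. Merle, \emph{Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations}, Rev. Mat. Iberoam. 27 (2011), 273--302.

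\bibitem{GM} L. Glangetas and F. Merle, \emph{Existence of self-similar blow-up solutions for Zakharov equation in dimension two. I}, Comm. Math. Phys. 160 (1994), 173--215.

\bibitem{GN} Z. Guo and K. Nakanishi, \emph{The Zakharov system in 4D radial energy space below the ground state}, arXiv:1810.05794.

\bibitem{J} J. Jendrej, \emph{Construction of type II blow-up solutions for the energy-critical wave equation in dimension 5}, J. Funct. Anal. 272 (2017), 866--917.

\bibitem{JLR} J. Jendrej, A. Lawrie and C. Rodriguez, \emph{Dynamics of bubbling wave maps with prescribed radiation}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).

\bibitem{KST} J. Krieger, W. Schlag and D. Tataru, \emph{Renormalization and blow up for charge one equivariant critical wave maps}, Invent. Math. 171 (2008), 543--615.

\bibitem{KS1} J. Krieger and T. Schmid, \emph{Finite time blow up for the energy critical Zakharov system I: approximate solutions}, arXiv:2407.19971.

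\bibitem{KS2} J. Krieger and T. Schmid, \emph{Finite time blow up for the energy critical Zakharov system II: exact solutions}, arXiv:2407.19972.

\bibitem{L} J. Liu, \emph{Finite-time blow-up for radial negative-energy solutions of the Zakharov system in two and three dimensions}, arXiv:2611.38976.

\bibitem{M90} F. Merle, \emph{Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity}, Comm. Math. Phys. 129 (1990), 223--240.

\bibitem{M96} F. Merle, \emph{Blow-up results of viriel type for Zakharov equations}, Comm. Math. Phys. 175 (1996), 433--455.

\bibitem{OT} T. Ozawa and Y. Tsutsumi, \emph{Existence and smoothing effect of solutions for the Zakharov equations}, Publ. Res. Inst. Math. Sci. 28 (1992), 329--361.

\bibitem{P} G. Perelman, \emph{Blow up dynamics for equivariant critical Schr\"odinger maps}, Comm. Math. Phys. 330 (2014), 69--105.

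\bibitem{PTV} F. Planchon, N. Tzvetkov and N. Visciglia, \emph{On the growth of Sobolev norms for NLS on 2- and 3-dimensional manifolds}, Anal. PDE 10 (2017), 1123--1147.

\bibitem{RS} P. Rapha\"el and J. Szeftel, \emph{Existence and uniqueness of minimal blow-up solutions to an inhomogeneous mass critical NLS}, J. Amer. Math. Soc. 24 (2011), 471--546.

\bibitem{Y} Y. Yin, \emph{Smooth asymptotically self-similar blow up for the scalar Zakharov system in dimension 3}, arXiv:2611.12052.

\bibitem{Z} V. E. Zakharov, \emph{Collapse of Langmuir waves}, Soviet Phys. JETP 35 (1972), 908--914.

\end{thebibliography}

\end{document}
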